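\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\eps{\varepsilon}
\def\cG{{\mathcal G}}
\def\cZ{{\mathcal Z}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cL{{\mathcal L}}
\def\cU{{\mathcal U}}
\def\cC{{\mathcal C}}
\def\Ham{\mathrm{Ham}}
\def\OHam{\overline{\mathrm{Ham}}}
\def\Hameo{\mathrm{Hameo}}
\def\FHomeo{\mathrm{FHomeo}}
\def\Ext{\mathrm{Ext}}
\def\Int{\mathrm{int}\,}
\def\ini{\mathrm{in}}
\def\ter{\mathrm{ter}}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{On the quotients of the group of area-preserving homeomorphisms of a surface}
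\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the proper quotients of the group of Hamiltonian homeomorphisms of a closed symplectic surface or of a disc. They are exactly the cotorsion abelian groups of cardinality at most continuum. In particular, this group has subgroups of every finite index. We also compute its abelianization modulo torsion, which is isomorphic to $\R\times\widehat\Z^{\N}$. The proofs use no Floer theory.
\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be either a closed connected symplectic surface or an open disc of finite area. We study the group
$$G=\OHam(M,\omega)$$
of $C^0$ limits of Hamiltonian diffeomorphisms, where the supports of an approximating sequence are required to stay in a compact set. On the sphere, $G$ is the group of all homeomorphisms preserving area and orientation. On the disc it is the group of all compactly supported area-preserving homeomorphisms. In general it is the kernel of the mass-flow homomorphism.

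Fathi \cite{Fa} proved that the kernel of the mass flow is simple in dimensions three and higher, and asked what happens for surfaces. It is now known that $G$ is never simple. This was shown for the disc in \cite{CHS1}, for the sphere in \cite{CHS2,PS1}, and in general in \cite{CHMSS1}. These works also opened the study of the normal subgroups of $G$. Buhovsky \cite{Bu} separated the group $\Hameo$ of Oh and M\"uller from the group $\FHomeo$ of finite energy homeomorphisms of the sphere, embedded $l^\infty/c_0$ in their quotient, and raised the problem of understanding the algebraic structure of that quotient. Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CHMSS2} found a still smaller normal subgroup, constructed epimorphisms onto $\R$, and proved that the commutator subgroup is simple.

By the last result every proper quotient of $G$ is abelian. What remains of Fathi's question is thus to say which quotients occur, and to describe the abelianization
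$$A=G/[G,G].$$
According to the summary in \cite[Section 1.6]{CHMSS2}, all that was known about $A$ there is that it contains a copy of $\R$ and has the same cardinality. The homomorphisms produced by spectral invariants take values in real vector spaces, and they do not reveal, for instance, whether $G$ has a finite quotient. In this article we find all the quotients of $G$, and we compute $A$ up to torsion. We need two definitions.

\begin{definition}
An abelian group $C$ is {\em cotorsion} if $\Ext(J,C)=0$ for every torsion-free abelian group $J$. Equivalently, $\Ext(\Q,C)=0$.
\end{definition}

Divisible groups, abelian groups of finite exponent and compact abelian groups are cotorsion. The group $\Z$ is not.

\begin{definition}[\cite{OM}]
An element $\varphi\in G$ belongs to $\Hameo(M,\omega)$ if there are smooth Hamiltonians $H_j$, supported in a common compact set and converging uniformly, whose flows converge uniformly to a path of homeomorphisms ending at $\varphi$.
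\end{definition}

Our main result is:

\begin{theorem}\label{thm:main}
For a group $C$ the following are equivalent:
\begin{enumerate}
\item[(1)] $C$ is isomorphic to the quotient of $G$ by a non-trivial normal subgroup.
\item[(2)] $C$ is a cotorsion abelian group of cardinality at most continuum.
\end{enumerate}
When these hold, there is an epimorphism $G\to C$ whose restriction to $\Hameo(M,\omega)$ is also onto.
\end{theorem}

\begin{corollary}\label{cor:main}
Every finite abelian group, and every group of $p$-adic integers, is a quotient of $G$, of $\FHomeo(M,\omega)$ and of $\Hameo(M,\omega)$. For each $m\ge2$ the group $G$ has $2^{2^{\aleph_0}}$ subgroups of index $m$, and it is not generated by $m$-th powers.
\end{corollary}

For example, some area-preserving homeomorphism in the identity component of the sphere is not a product of squares in that group. This cannot happen for area-preserving diffeomorphisms of the sphere, or for the kernel of the mass flow in higher dimensions, since those groups are simple.

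\subsection{The abelianization}

Let $\Z^{(\N)}\subset\Z^\N$ be the subgroup of finitely supported sequences, and put $\cZ=\Z^\N/\Z^{(\N)}$. Let $\widehat\Z$ be the profinite completion of $\Z$. As an abstract group, $\cZ$ is isomorphic to $\R\times\widehat\Z^\N$. Theorem \ref{thm:main} will be deduced from:

\begin{theorem}\label{thm:ab}
The group $A$ is cotorsion and has a direct summand isomorphic to $\cZ$. If $T\subset A$ is the torsion subgroup, then
$$A/T\;\cong\;\R\times\widehat\Z^{\N}.$$
\end{theorem}

The summand is explicit. We construct diffeomorphisms $\varphi_1,\varphi_2,\ldots$ supported in disjoint discs which shrink to a point, and the class of $(n_j)\in\Z^\N$ is sent to the class of $\prod_j\varphi_j^{n_j}$. We do not determine $T$; see Section \ref{sec:remarks}.

\subsection{Quasimorphisms with integer values}

In a vector space every element is divisible by $m$, so we need invariants that take values in a lattice. Let $\Lambda_N$ be the group of integrable functions $f:[0,1]\to\Z^N$, with the norm
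$$\|f\|=\int_0^1\sum_{k=1}^N|f_k(t)|\,dt,$$
and let ${\bf 1}\in\Lambda_N$ be the constant function $(1,\ldots,1)$.

\begin{proposition}\label{prop:qm}
Let $M$ be closed and let $U\subset M$ be an open disc. There are $\Delta\ge1$ and $\delta>0$ with the following property. For every integer $N\ge1$ and every $\beta>0$ there exist a map $Q:\Ham(M)\to\Lambda_N$ and a diffeomorphism $\varphi$ such that:
\begin{enumerate}
\item[(1)] $Q(g^{-1})=-Q(g)$ and $\|Q(gh)-Q(g)-Q(h)\|\le\Delta$ for all $g,h$.
\item[(2)] $Q(h)=0$ whenever $d_{C^0}(h,1)<\delta$.
\item[(3)] $Q(\varphi)={\bf 1}$.
\item[(4)] $\varphi$ lies in the commutator subgroup of $\Ham(U)$, and is generated by a Hamiltonian compactly supported in $U$ with $\max|H|<\beta$.
\end{enumerate}
\end{proposition}

It is essential that $\Delta$ and $\delta$ do not depend on $N$. For $m\ge2$ the distance from ${\bf 1}$ to $m\Lambda_N$ equals $N$. So for large $N$ the map $\varphi$ cannot be $C^0$ close to a product of an $m$-th power and a few commutators.

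Here is the idea of the construction. To four points of $M$ we attach a hyperbolic graph, whose vertices are actual arcs joining these points. A diffeomorphism determines a geodesic in this graph, and $Q$ counts certain patterns along it. Each pattern comes with a division of almost all of $M$ into four pieces. The areas of the pieces can be read off from the geodesic, and this yields arbitrarily many distinguishable types of patterns. A pattern is visible from a set of quadruples of definite measure, and we count it only once. Averaging over quadruples is used to decide whether a pattern is present and to bound the defect. The counts themselves are not averaged, so they remain integers.

Several ingredients come from earlier work. Counting quasimorphisms are due to Brooks \cite{Br}, and for actions on hyperbolic graphs see Bestvina and Fujiwara \cite{BF}. Reducing many counts modulo $m$ is the method of Rhemtulla \cite{Rh} and of Bestvina, Bromberg and Fujiwara \cite{BBF} for verbal width. Averaging over configurations of points is due to Gambaudo and Ghys \cite{GG}. Graphs of actual curves were introduced by Bowden, Hensel and Webb \cite{BHW}. Jia and Webb \cite{JW} built area into such a graph and obtained $C^0$ continuous quasimorphisms on $\Ham(S^2)$, and Jia and Long \cite{JL} developed projections to subsurfaces in this setting. Our proof of hyperbolicity uses the unicorn paths of \cite{HPW}; for isotopy classes of arcs with distinct endpoints see \cite{FGM,Ko}. Four discs filling almost all of the sphere also appear in the recent solution of the equator problem \cite{PS2}. The link between non-simplicity and $C^0$ stable invariants at all scales was found by Le Roux \cite{LR}; see also \cite{EPP}. Finally, infinite products were used in a similar way for big mapping class groups by Domat \cite{Do}, and cotorsion groups arise from infinite products in wild topology \cite{HH}.

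\subsection{Notation and preliminary remarks}

For an open set $U$, $\Ham(U)$ denotes the group generated by Hamiltonians with compact support in $U$. The identity map is denoted by $1$. On a closed surface we fix a Riemannian metric, put $d_{C^0}(g,h)=\max_z\mathrm{dist}(g(z),h(z))$, and normalize $\omega(M)=1$. The product measure on $M^4$ is denoted by $\nu$.

In a connected graph, $[u,v]$ is any geodesic from $u$ to $v$, and
$$(u|v)_w=\tfrac12\bigl(d(w,u)+d(w,v)-d(u,v)\bigr)$$
is the Gromov product. The symbol $O(1)$ stands for a quantity bounded by an absolute constant. All our graphs will be hyperbolic with an absolute constant. Hence $(u|v)_w=d(w,[u,v])+O(1)$, and a bounded number of points, together with geodesics joining them, can be mapped to a tree with additive distortion $O(1)$ \cite[Chapter 2]{GH}. The words ``by tree approximation'' indicate an estimate which is checked in that tree.

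\section{Proofs}

We use the following known results.

\smallskip
\noindent{\bf (F1)} Let $G_0$ be the identity component of the group of compactly supported area-preserving homeomorphisms of $M$. Then $[G_0,G_0]$ is simple \cite[Section 1.4]{CHMSS2}. The proof does not involve spectral invariants.

\smallskip
\noindent{\bf (F2)} For every cover of $M$ by open discs, $G$ is generated by the subgroups $\OHam(V)$, with $V$ in the cover \cite[Theorem 6.6]{Fa}; see also \cite{LR,Se}.

\smallskip
\noindent{\bf (F3)} Quotients of cotorsion groups are cotorsion. A torsion-free cotorsion group $X$ is a direct summand of any abelian group $Y$ in which it is {\em pure}, that is, in which $X\cap mY=mX$ for all $m\ge1$. Such an $X$ is determined up to isomorphism by the $\Q$-dimension of its maximal divisible subgroup and by the $\Z/p$-dimensions of $X/pX$, $p$ prime. The group $\cZ$ is torsion-free and cotorsion. See \cite[Sections 38, 40, 42, 54]{Fu}.

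\smallskip
We first derive the theorems from Proposition \ref{prop:qm}. The proposition is proved in Section \ref{sec:prop}, using four lemmas which are stated in Section \ref{sec:graphs} and proved in Section \ref{sec:lemmas}.

\subsection{Proof of Theorem \ref{thm:ab}}\label{sec:ab}

{\em The group $A$ is cotorsion.} Let $V$ be any open disc. Cover $M$ by discs each of which can be moved into $V$ by a Hamiltonian diffeomorphism. By (F2), every class in $A$ has a representative in $\OHam(V)$.

The group $\Q$ has a presentation with generators $e_i=1/i!$ and relations $e_i=(i+1)e_{i+1}$. So $\Ext(\Q,A)=0$ means that for all $b_1,b_2,\ldots\in A$ the system
$$x_i=b_i+(i+1)x_{i+1},\qquad i\ge1,$$
has a solution in $A$. Represent the $b_j$ by elements $g_j$ supported in disjoint discs which shrink to a point. Then the products $\prod_{j\ge i}g_j^{\,j!/i!}$ converge in $G$, and their classes solve the system.

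\smallskip
{\em A homomorphism $\cZ\to A$.} If $M$ is a disc, we regard it as an open subset of a sphere and apply Proposition \ref{prop:qm} on that sphere. We choose inductively disjoint discs $U_j$, lying in a fixed compact subset of $M$ and shrinking to a point. Let $\Delta_j,\delta_j$ be the constants given by the proposition for $U_j$. We require that $U_j$ have diameter less than $\delta_i/2$ for all $i<j$.

Suppose that $\varphi_1,\ldots,\varphi_{j-1}$ and $U_j$ have been chosen. By subdividing Hamiltonian isotopies, find $\ell_j\ge1$ such that each of $\varphi_1,\ldots,\varphi_{j-1}$ is a product of at most $\ell_j$ Hamiltonian diffeomorphisms at $C^0$ distance less than $\delta_j$ from the identity. Apply the proposition to $U_j$ with
$$N=N_j\ge j^2\ell_j\Delta_j,\qquad \beta=2^{-j},$$
and call the result $Q_j,\varphi_j$. For $n=(n_j)\in\Z^\N$ put
$$\Phi_j(n)=\varphi_1^{n_1}\cdots\varphi_j^{n_j},\qquad \Phi(n)=(C^0)\lim_{j\to\infty}\Phi_j(n).$$
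Then $\Phi:\Z^\N\to G$ is a homomorphism. By property (4) it maps $\Z^{(\N)}$ into $[G,G]$, so it induces $\iota:\cZ\to A$.

Suppose that $\Phi(n)=\psi^m[f_1,g_1]\cdots[f_r,g_r]$ in $G$, where $m\ge0$. We claim that for every $j$,
\begin{equation}\label{eq:key}
\mathrm{dist}(n_j,m\Z)\le\frac{m+4r+1}{j^2}+\frac1j\max_{i\le j}|n_i|.
\end{equation}
Indeed, $d_{C^0}(\Phi(n),\Phi_j(n))\le\delta_j/2$. Replace $\psi,f_i,g_i$ by sufficiently close Hamiltonian diffeomorphisms $\tilde\psi,\tilde f_i,\tilde g_i$. We obtain
$$\Phi_j(n)=h\,\tilde\psi^m[\tilde f_1,\tilde g_1]\cdots[\tilde f_r,\tilde g_r],\qquad d_{C^0}(h,1)<\delta_j.$$
By properties (1) and (2),
$$\|Q_j(\Phi_j(n))-mQ_j(\tilde\psi)\|\le(m+4r+1)\Delta_j.$$
On the other hand, $\Phi_j(n)$ is a product of $|n_j|$ factors $\varphi_j^{\pm1}$ and at most $\ell_j\sum_{i<j}|n_i|$ factors on which $Q_j$ vanishes. Hence
$$\|Q_j(\Phi_j(n))-n_j{\bf 1}\|\le j\ell_j\Delta_j\max_{i\le j}|n_i|.$$
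Since $Q_j(\tilde\psi)$ has integer values, $\|n_j{\bf 1}-mQ_j(\tilde\psi)\|\ge N_j\,\mathrm{dist}(n_j,m\Z)$. These three inequalities give (\ref{eq:key}).

\smallskip
{\em The map $\iota$ is injective and its image is pure.} If $\Phi(n)\in[G,G]$, use (\ref{eq:key}) with $m=0$. If $n$ were unbounded, there would be infinitely many $j$ with $|n_j|=\max_{i\le j}|n_i|\ge1$, and (\ref{eq:key}) fails for large such $j$. So $n$ is bounded, and then (\ref{eq:key}) gives $n_j=0$ for large $j$. Thus $\iota$ is injective.

Now suppose that $\iota([n])\in mA$ with $m\ge1$. Write $n=mn'+n''$ with $0\le n''_j<m$. Then $\iota([n''])\in mA$, and (\ref{eq:key}) applied to $n''$ shows that $n''_j=0$ for large $j$. Hence $[n]\in m\cZ$.

By (F3), $\iota(\cZ)$ is a direct summand of $A$.

\smallskip
{\em The group $A/T$.} All the dimensions listed in (F3) equal the continuum for $\cZ$. Indeed, $\cZ/p\cZ=(\Z/p)^\N/(\Z/p)^{(\N)}$, and the classes of all sequences $(j!\,n_j)$ lie in the maximal divisible subgroup. They also equal the continuum for $\R\times\widehat\Z^\N$. The group $A/T$ is torsion-free and cotorsion, has cardinality at most continuum, and has $\cZ$ as a direct summand. So it has the same dimensions, and the three groups are isomorphic.

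\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}

Let $\Gamma\subset G$ be a non-trivial normal subgroup. The mass flow has abelian target, so $[G_0,G_0]\subset G$. The intersection $\Gamma\cap[G_0,G_0]$ is normal in $[G_0,G_0]$. It contains $[\Gamma,G]$, which is non-trivial because $G$ has trivial centre. By (F1), $\Gamma\supset[G_0,G_0]\supset[G,G]$. Thus $G/\Gamma$ is a quotient of $A$, and (1) implies (2) by Theorem \ref{thm:ab} and (F3).

Conversely, let $C$ be as in (2). Choose a family $(S_t)_{t\in\R}$ of infinite subsets of $\N$ with pairwise finite intersections, and let $\chi_t\in\Z^\N$ be the indicator function of $S_t$. A finite sum $\sum c_t\chi_t$ takes the value $c_t$ at all but finitely many points of $S_t$. Therefore the classes $[\chi_t]$ are a basis of a free abelian subgroup $F\subset\cZ$, and $F$ is pure. Since $\cZ$ is torsion-free, so is $\cZ/F$.

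Choose an epimorphism $F\to C$. It extends to $\cZ$, because $\Ext(\cZ/F,C)=0$. Composing with a left inverse $A\to\cZ$ of $\iota$, we obtain an epimorphism $G\to C$. Its kernel contains $[G,G]\ne\{1\}$.

The elements $\Phi(\chi_t)$ are mapped to generators of $C$, and they lie in $\Hameo(M,\omega)$. Indeed, $\varphi_j$ is generated by a Hamiltonian $H_j$ supported in $U_j$ with $\max|H_j|<2^{-j}$. So the partial sums of $\sum_{j\in S_t}H_j$ converge uniformly, and so do their flows. This proves the theorem.

The first assertion of the corollary follows since $\Hameo\subset\FHomeo\subset G$. For the second, take for $C$ a direct sum of continuum many copies of $\Z/m$. It has $2^{2^{\aleph_0}}$ subgroups of index $m$, and all $m$-th powers of $G$ are mapped to zero in it.

\subsection{Graphs of arcs}\label{sec:graphs}

From now on $M$ is closed. Let $p=(p_1,p_2,p_3,p_4)$ be four distinct points, which we call {\em marked}. A {\em $p$-arc} is an embedded piecewise smooth arc which joins two marked points and avoids the other two. Two $p$-arcs are {\em adjacent} if they meet only at marked points, and leave each common endpoint in different directions. This defines a graph $\cG_p$. We stress that its vertices are arcs and not isotopy classes. A diffeomorphism $g$ induces an isomorphism $\cG_p\to\cG_{gp}$.

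\begin{lemma}\label{lem:hyp}
The graph $\cG_p$ is connected, and is hyperbolic with an absolute constant.
\end{lemma}

A {\em frame} is an ordered quadruple $D=(D_1,\ldots,D_4)$ of disjoint compact connected subsurfaces with smooth boundary, called its {\em holes}. The complement of their interiors is the {\em gap} of $D$. Suppose that each hole contains one marked point in its interior. A vertex of $\cG_p$ is {\em adapted} to $D$ if, for each $i$, it is within distance $3$ of a $p$-arc disjoint from $D_i$.

\begin{lemma}\label{lem:sep}
Let $u,v$ be adapted to a frame $D$, and let $u',v'$ be adapted to a frame $D'$. Suppose that some hole of $D'$ meets a hole of $D$ which contains a different marked point. Then for each $K\ge0$, the set of points within distance $K$ of both $[u,v]$ and $[u',v']$ has diameter at most $6K+O(1)$.
\end{lemma}

\begin{lemma}\label{lem:move}
Let $p,p'$ differ only in their $i$-th points. Suppose that $p_i$ and $p_i'$ lie in the interior of a compact connected subsurface $X$ which contains none of the other three points. Let $u,v,\zeta$ be arcs which are both $p$-arcs and $p'$-arcs, all with the same two endpoints, and let $u,v$ be disjoint from $X$. Then the values of $(u|\zeta)_v$ in $\cG_p$ and in $\cG_{p'}$ differ by $O(1)$.
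\end{lemma}

Next we assign vertices to diffeomorphisms. Call $p$ {\em regular} if no $p_j$ lies in the cut locus of another $p_i$, and each minimizing geodesic $\gamma(p_i,p_j)$ is a $p$-arc. Regular quadruples form an open set of full measure, on which these geodesics vary continuously. The arcs $\gamma(p_i,p_j)$ and $\gamma(p_i,p_k)$ are adjacent for $j\ne k$, since otherwise one would contain the other. So the six arcs $\gamma(p_i,p_j)$ are pairwise at distance at most $2$.

For $x\in\Ham(M)$, we say that $p$ is {\em generic} for $x$ if $x^{-1}p$ is regular, and then we put
$$x_p=x\bigl(\gamma(x^{-1}p_1,x^{-1}p_2)\bigr)\in\cG_p.$$
Thus $(gx)_{gp}=g(x_p)$. The word ``generic'' alone means generic for the finitely many diffeomorphisms under discussion. We write $d_p(x,y)$ for $d(x_p,y_p)$, and $(x|y)^p_w$ for the Gromov product of $x_p,y_p$ at $w_p$.

\begin{lemma}\label{lem:rho}
There are absolute constants $\eps>0$, $c\ge1$, and numbers $\rho^p_w(x,y)=\rho^p_w(y,x)$, defined for $w,x,y\in\Ham(M)$ and generic $p$, such that:
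\begin{enumerate}
\item[(1)] $c^{-1}\exp(-\eps(x|y)^p_w)\le\rho^p_w(x,y)\le c\exp(-\eps(x|y)^p_w)$.
\item[(2)] $\rho^p_w(x,z)\le\rho^p_w(x,y)+\rho^p_w(y,z)$.
\item[(3)] $\rho^{gp}_{gw}(gx,gy)=\rho^p_w(x,y)$, and $\rho^p_w(x,y)$ is lower semicontinuous in $p$.
\end{enumerate}
Moreover, $d_p(x,y)$ is a locally bounded function of the generic quadruple $p$. For an open set $O\subset M$, the distance from $x_p$ to the set of $p$-arcs contained in $O$ is locally bounded where that set is non-empty.
\end{lemma}

\subsection{Proof of Proposition \ref{prop:qm}}\label{sec:prop}

The proof involves absolute constants $C_0,\theta,K_0,K,R,R'$, chosen in this order. Once one of them has been chosen, $O(1)$ is allowed to depend on it. There is also a length $L$, which is taken large compared with all of them. None of these numbers depends on $N$ or $\beta$.

\subsubsection{The diffeomorphism $\varphi$}

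Let $B\subset U$ be a closed Riemannian ball, so small that minimizing geodesics between its interior points stay in its interior. Choose a smooth arc $e$ which cuts $B$ into two discs, and a smooth arc $e'\subset U$ which joins two further points of $\partial B$ outside $B$. The graph $\partial B\cup e\cup e'$ cuts $M$ into four regions, and we arrange that their areas be distinct. Removing a thin regular neighbourhood of this graph, we get a frame $E$ with $E_1,E_2\subset\Int B$. We make its gap lie in $U$, and its area $\eta$ so small that
\begin{equation}\label{eq:eta}
4\eta<\omega(E_i),\qquad \eta<|\omega(E_i)-\omega(E_j)|\quad(i\ne j).
\end{equation}
Put
$$\Omega=\Int E_1\times\cdots\times\Int E_4,\qquad a=\nu(\Omega).$$
The constants $\Delta$ and $\delta$ will depend only on $a$ and the metric.

Let $Y$ be the open set of regular quadruples which have two points in the interior of the same hole of $E$. Choose a compact $Y_0\subset Y$ with $\nu(Y\setminus Y_0)<a/4$. By Lemma \ref{lem:rho} there is $b$ such that, for $p\in Y_0$, the vertex $1_p$ is within distance $b$ of a $p$-arc contained in a hole of $E$. We also require that $L>2b$.

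Now let $N$ and $\beta$ be given. In the gap of $E$ choose arcs $e_1,\ldots,e_{2N}$ parallel to $e$, which divide the area of $B$ in distinct proportions. Let $W_l$ be a thin regular neighbourhood of $\partial B\cup e_l\cup e'$ inside the gap of $E$. It is a sphere with four holes, and it is the gap of a frame $D^l$ with $E_i\subset D^l_i$. We take these neighbourhoods so thin that
\begin{equation}\label{eq:labels}
|\omega(D^l_1)-\omega(D^{l'}_1)|>\max(\omega(W_l),\omega(W_{l'}))\qquad(l\ne l').
\end{equation}

Fix $q\in\partial B$. The group $\pi_1(W_l,q)$ is generated by three smooth simple loops, each of which bounds a disc in $U$. Around such a loop take an annulus in $\Int W_l$ with coordinates $(s,\vartheta)\in[-r,r]\times\R/\Z$, in which $\omega=ds\wedge d\vartheta$ and the loop is $\{s=0\}$. Take a function $H(s)$ with $0\le H'\le1$, $H'(0)=1$, and $H'=0$ near $\pm r$. Extend it by constants, normalized to vanish outside a disc in $U$. Its flow is supported in the annulus, pushes $q$ once around the loop, and has Hamiltonian bounded by $2r$.

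Regard $(W_l,q)$ as a sphere with five punctures. Pushing $q$ along the commutator subgroup of $\pi_1(W_l,q)$ gives an infinite normal subgroup of the pure mapping class group. Such a subgroup contains a pseudo-Anosov class \cite[Chapter 7]{Iv}. A pseudo-Anosov class has positive translation length in the curve graph \cite{MM}. Consider the graph of isotopy classes of arcs in $W_l\setminus\{q\}$ joining distinct boundary components, with edges for disjointness. It maps to the curve graph by an equivariant Lipschitz map, so a suitable power of our class moves every vertex of it by at least $L$.

This power is represented by a word in the three pushes with zero exponent sums. Let $\phi_l$ be the resulting diffeomorphism. It lies in the commutator subgroup of $\Ham(U)$, fixes $q$, and fixes the holes of $D^l$ pointwise. The word does not depend on $r$. So for small $r$ the diffeomorphism
$$\varphi=\phi_1\phi_2\cdots\phi_{2N}$$
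has property (4).

We claim that
\begin{equation}\label{eq:long}
d_p(1,\phi_l)\ge L\qquad\text{for all regular }p\in\Omega.
\end{equation}
The arcs $1_p\subset\Int B$ and $(\phi_l)_p=\phi_l(1_p)$ avoid $q$. Take a geodesic in $\cG_p$ between them, and perturb its vertices near $q$ so that they all avoid $q$. Each of these arcs contains a subarc which crosses $W_l$ from one hole to another. Subarcs of adjacent arcs are disjoint, and we can choose the last subarc to be the $\phi_l$-image of the first. This proves (\ref{eq:long}).

\subsubsection{Links and patterns}

For $g\in\Ham(M)$ and a generic $p\in g\Omega$, we call the geodesic $[g_p,(g\phi_l)_p]$ a {\em link with label $l$}. By (\ref{eq:long}) its length is at least $L$. Its endpoints are adapted to $gD^l$, and hence to $gE$. To see this, we may assume that $g=1$. The arc $1_p$ lies in $B$, so it misses $D^l_3$ and $D^l_4$. It is adjacent to any $p$-arc from $p_3$ to $p_4$ outside $B$, and such an arc misses $D^l_1$ and $D^l_2$. For the other endpoint apply $\phi_l$.

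Consider two links in the same graph $\cG_p$ with labels $l\ne l'$, and their frames $gD^l$ and $g'D^{l'}$. If each hole of one frame met only the hole of the other with the same index, then the areas of the first holes would differ by at most the area of a gap. This contradicts (\ref{eq:labels}). So Lemma \ref{lem:sep} gives:

\begin{itemize}
\item[(S)] For every $\kappa\ge0$, the set of points within distance $\kappa$ of two links with different labels has diameter at most $6\kappa+O(1)$.
\end{itemize}

A {\em pattern of type $k$} is a pair $P=(k,g)$ with $1\le k\le N$ and $g\in\Ham(M)$. We put
$$P^-=g\phi_{2k-1}^{-1},\qquad P^0=g,\qquad P^+=g\phi_{2k},\qquad \Omega(P)=g\Omega.$$
We call $\Omega(P)$ the {\em box} of $P$; it has measure $a$. For generic $p\in\Omega(P)$ the pattern gives two consecutive links, with labels $2k-1$ and $2k$. By (S), $(P^-|P^+)^p_{P^0}=O(1)$. The group $\Ham(M)$ acts on patterns by left multiplication.

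The position of a diffeomorphism relative to a pattern hardly depends on $p$:

\begin{itemize}
\item[(I)] For a pattern $P$ and $z\in\Ham(M)$, each of the two numbers $(P^0|z)^p_{P^\pm}$ varies by $O(1)$ as $p$ ranges over the generic quadruples in $\Omega(P)$.
\end{itemize}

Indeed, two generic quadruples in the box can be joined by eight moves, each changing one point, through generic quadruples in the box. (Pass through an auxiliary quadruple; almost every one will do.) Consider a move from $p$ to $p'$ which changes the $i$-th point, and put $X=gE_i$. For $w\in\{P^-,P^0,P^+\}$, the disc $w(B)$ contains $gE_1\cup gE_2$ and misses $gE_3\cup gE_4$. If $i\in\{3,4\}$, then $w_p=w_{p'}$ is an arc from $p_1$ to $p_2$ which misses $X$. If $i\in\{1,2\}$, replace $w_p$ and $w_{p'}$ by one arc from $p_3$ to $p_4$ outside $w(B)$; it is adjacent to both and misses $X$. In either case replace $z_p$ and $z_{p'}$ by the arc $z(\gamma(z^{-1}p_j,z^{-1}p_{j'}))$ with the same endpoints $p_j,p_{j'}$, which is within distance $2$ of each. Now (I) follows from Lemma \ref{lem:move}.

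\subsubsection{Patterns along a geodesic}

For $\kappa\ge0$, we say that $x$ is {\em $\kappa$-before} $P$ if $(P^0|x)^p_{P^-}\le\kappa$ for all generic $p\in\Omega(P)$. We say that $y$ is {\em $\kappa$-after} $P$ if $(P^0|y)^p_{P^+}\le\kappa$ for all such $p$. If both hold, $P$ is {\em $\kappa$-between} $x$ and $y$. The order of $x$ and $y$ matters.

Suppose that $P$ is $\kappa$-between $x$ and $y$, that $L$ is large compared with $\kappa$, and that $p\in\Omega(P)$ is generic. The function
$$\tau(w)=(w|y)^p_x\in[0,d_p(x,y)]$$
gives, up to $O(1)$, the position of the projection of $w_p$ to $[x_p,y_p]$. By tree approximation, the vertices $P^-_p,P^0_p,P^+_p$ lie within $\kappa+O(1)$ of $[x_p,y_p]$, in this order. The interval
$$I_p(P)=[\tau(P^-),\tau(P^+)]$$
is divided by $\tau(P^0)$ into two {\em halves}, each of length at least $L/2$. In particular $d_p(x,y)\ge L$. The part of $[x_p,y_p]$ corresponding to a half stays within $\kappa+O(1)$ of the corresponding link, and we give the half the label of that link.

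We now choose the constants. Put $x_l=\phi_1\cdots\phi_l$, so that $x_0=1$ and $x_{2N}=\varphi$. For generic $p\in\Omega$, the geodesic from $(x_{l-1})_p$ to $(x_l)_p$ is a link with label $l$. By (S), $(x_{l-1}|x_{l+1})^p_{x_l}=O(1)$. Since the links are long, the usual induction for broken geodesics in a hyperbolic space gives $(x_i|x_j)^p_{x_l}=O(1)$ for $i\le l\le j$. Thus, for an absolute constant $C_0$, the patterns
$$P_k=(k,x_{2k-1}),\qquad 1\le k\le N,$$
are $C_0$-between $1$ and $\varphi$. Here $P_k^-=x_{2k-2}$, $P_k^+=x_{2k}$ and $\Omega(P_k)=\Omega$.

For any pattern $P$ define
$$\sigma^\pm_P(x)=\frac1a\int_{\Omega(P)}\rho^p_{P^\pm}(P^0,x)\,d\nu(p),\qquad t_P(x,y)=\min\bigl(\sigma^-_P(x),\sigma^+_P(y)\bigr).$$
By Lemma \ref{lem:rho}(1) we can choose $\theta>0$ such that $t_P(x,y)>2\theta$ whenever $P$ is $C_0$-between $x$ and $y$. By the same inequalities and (I), we can choose $K_0$ such that $t_P(x,y)>\theta$ implies that $P$ is $K_0$-between $x$ and $y$.

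Suppose that $P$ is $K_0$-between $x$ and $y$, and that $\tau(z)\ge\tau(P^+)$ for one generic $p\in\Omega(P)$. By tree approximation $(P^0|z)^p_{P^+}=O(1)$, and by (I) this holds for all generic $p\in\Omega(P)$. The same applies at the other end. So we can choose $K\ge K_0$ such that:

\begin{itemize}
\item[(C)] Let $t_P(x,y)>\theta$. If $z$ is neither $K$-after nor $K$-before $P$, then $\tau(z)\in I_p(P)$ for every generic $p\in\Omega(P)$.
\end{itemize}

From now on ``before'', ``after'' and ``between'' refer to this $K$. If $P$ is between $x$ and $y$, then tree approximation gives, for generic $p\in\Omega(P)$,
\begin{equation}\label{eq:after}
\begin{aligned}
z\text{ after }P\ &\Longrightarrow\ \tau(z)\ge\tau(P^+)-O(1),\\
z\text{ before }P\ &\Longrightarrow\ \tau(z)\le\tau(P^-)+O(1).
\end{aligned}
\end{equation}

\subsubsection{Equivalent patterns}

By (S), we can choose $R$ such that two halves with different labels, lying along the same geodesic in either direction, overlap in length at most $R/4$.

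Let $P,P'$ be between $x$ and $y$, and let $p\in\Omega(P)\cap\Omega(P')$ be generic. We claim that
\begin{equation}\label{eq:overlap}
\begin{gathered}
\text{if }|I_p(P)\cap I_p(P')|>R,\text{ then $P,P'$ have the same type}\\
\text{and }|\tau(P^0)-\tau(P'^0)|\le R.
\end{gathered}
\end{equation}
Indeed, some half of $P$ overlaps some half of $P'$ by more than $R/4$, so these halves have the same label, and the types agree. Say they are the first halves and $\tau(P^0)\le\tau(P'^0)$; the other cases are symmetric. The second half of $P$ then overlaps the first half of $P'$ in length at least $\min(L/2,\tau(P'^0)-\tau(P^0))$. Their labels differ, so $\tau(P'^0)-\tau(P^0)\le R/4$.

In the situation of (\ref{eq:overlap}) we have $d_p(P^0,P'^0)\le R'$ for an absolute constant $R'$. For arbitrary patterns, write
$$P\sim P'\quad\text{if}\quad d_p(P^0,P'^0)\le R'\ \text{ for some generic }p\in\Omega(P)\cap\Omega(P').$$
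This definition does not refer to $x$ and $y$.

\begin{lemma}\label{lem:classes}
Fix $x,y$, and consider the set of patterns between $x$ and $y$. Below, $p$ is any generic quadruple in $\Omega(P)\cap\Omega(P')$.
\begin{enumerate}
\item[(1)] If $P\not\sim P'$, then $|I_p(P)\cap I_p(P')|\le R$.
\item[(2)] If $P\sim P'$, then $P,P'$ have the same type and $|\tau(P^0)-\tau(P'^0)|\le R$.
\item[(3)] On this set $\sim$ is an equivalence relation with finitely many classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is the definition of $R'$.

For (2), at some quadruple we have $(P^0|P'^0)_{P^\pm}\ge L-R'$. By (I), at $p$ these products are at least $L-O(1)$. Since $P'^0_p$ is within $O(1)$ of $[x_p,y_p]$, tree approximation gives
$$(P^0|P'^0)^p_{P^+}\le\max\bigl(\tau(P^+)-\tau(P'^0),0\bigr)+O(1).$$
Hence $\tau(P'^0)\le\tau(P^+)-L/2$, and similarly $\tau(P'^0)\ge\tau(P^-)+L/2$. So both $I_p(P)$ and $I_p(P')$ contain the interval of radius $L/2$ about $\tau(P'^0)$, and (\ref{eq:overlap}) applies.

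For (3), let $P\sim P'\sim P''$, with $P^0=g$, $P'^0=g'$, $P''^0=g''$. By (2), the second links of $P$ and $P'$ are $O(1)$-close along a length at least $L/2-R$. By Lemma \ref{lem:sep} for the frames $gE$ and $g'E$, the hole $g'E_i$ misses $gE_j$ for $j\ne i$. So $\omega(g'E_i\setminus gE_i)\le\eta$, and likewise $\omega(g'E_i\setminus g''E_i)\le\eta$. By (\ref{eq:eta}) the three boxes have a common generic point $p$. There $|\tau(P^0)-\tau(P''^0)|\le2R$ by (2), so $I_p(P)$ and $I_p(P'')$ overlap by more than $R$. By (1), $P\sim P''$.

For finiteness, choose a compact set of generic quadruples of measure greater than $1-a/2$. On it $d_p(x,y)$ is bounded, say by $d_0$. Take finitely many pairwise inequivalent patterns. By (1), for those whose box contains a given generic $p$, the numbers $\tau(P^+)$ are at least $1$ apart. So almost every point of the compact set lies in at most $d_0+1$ boxes. Each box meets this set in measure at least $a/2$. Hence there are at most $2(d_0+1)/a$ patterns.
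\end{proof}

\subsubsection{The map $Q$ and its defect}

For $s\in[\theta,2\theta]$, let $n^s_k(x,y)$ be the number of classes of type $k$ in the set
$$\cT^s(x,y)=\{P:\ t_P(x,y)>s\}.$$
It is a bounded non-increasing function of $s$. Define $\mathsf q(x,y)\in\Lambda_N$ by
$$\mathsf q(x,y)_k(t)=n_k^s(x,y)-n^s_k(y,x),\qquad s=(1+t)\theta,$$
and put $Q(g)=\mathsf q(1,g)$. Since Hamiltonian diffeomorphisms preserve $\nu$, we have $\mathsf q(gx,gy)=\mathsf q(x,y)$. Also $\mathsf q(y,x)=-\mathsf q(x,y)$. So property (1) follows, with $\Delta=O(1)/a$, once we show that for all $x,y,z$,
\begin{equation}\label{eq:cocycle}
\|\mathsf q(x,y)+\mathsf q(y,z)+\mathsf q(z,x)\|\le O(1)/a.
\end{equation}

Let $\cS_x$ be the set of patterns which are between $x$ and $y$ and also between $x$ and $z$. Let $\ini^s_k(x,y)$ be the number of classes of type $k$ in $\cS_x$ which meet $\cT^s(x,y)$. Similarly, let $\cS^y$ be the set of patterns which are between $x$ and $y$ and also between $z$ and $y$. Let $\ter^s_k(x,y)$ be the number of classes of type $k$ in $\cS^y$ which meet $\cT^s(x,y)$. Make the same definitions for all orderings of $x,y,z$. We prove that
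\begin{equation}\label{eq:A}
\sum_k\bigl|n^s_k(x,y)-\ini^s_k(x,y)-\ter^s_k(x,y)\bigr|\le 2/a\quad\text{for every }s,
\end{equation}
\begin{equation}\label{eq:B}
\int_\theta^{2\theta}\sum_k\bigl|\ini^s_k(x,y)-\ini^s_k(x,z)\bigr|\,ds\le O(1)/a,
\end{equation}
\begin{equation}\label{eq:B'}
\int_\theta^{2\theta}\sum_k\bigl|\ter^s_k(x,y)-\ter^s_k(z,y)\bigr|\,ds\le O(1)/a.
\end{equation}
These imply (\ref{eq:cocycle}). Indeed, replace each of the six counts $n$ by $\ini+\ter$. The resulting twelve terms group into three differences of the form (\ref{eq:B}) and three of the form (\ref{eq:B'}).

\smallskip
{\em Proof of (\ref{eq:A}).} The number $\ini^s_k(x,y)$ counts the classes of type $k$ in $\cT^s(x,y)$ having a member $P$ with $z$ after $P$. The number $\ter^s_k(x,y)$ counts those having a member $P'$ with $z$ before $P'$. No class is counted twice. Otherwise, at a generic point of $\Omega(P)\cap\Omega(P')$, (\ref{eq:after}) would give $\tau(P^+)\le\tau(P'^-)+O(1)$, contrary to Lemma \ref{lem:classes}(2).

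Choose one pattern from each class which is not counted at all. By (C), we have $\tau(z)\in I_p(P)$ for each chosen $P$ and each generic $p\in\Omega(P)$. For a given $p$ these intervals have length at least $L$ and overlap pairwise by at most $R$. At most two such intervals can share a point. So almost every quadruple lies in at most two of the chosen boxes. Each box has measure $a$, and therefore there are at most $2/a$ of them.

\smallskip
{\em Proof of (\ref{eq:B}).} A class $\cC\subset\cS_x$ contributes to the integral at most
$$\Bigl|\sup_{P\in\cC}t_P(x,y)-\sup_{P\in\cC}t_P(x,z)\Bigr|\le\sup_{P\in\cC}|\sigma^+_P(y)-\sigma^+_P(z)|.$$
In each class choose a pattern at which at least half of the last supremum is attained. By Lemma \ref{lem:rho}(2), the integral is at most
\begin{equation}\label{eq:sum}
\frac2a\int_{M^4}\ \sum_{P:\ p\in\Omega(P)}\rho^p_{P^+}(y,z)\,d\nu(p),
\end{equation}
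where the sum runs over the chosen patterns. Fix a generic $p$. We have $\tau(z)=(y|z)^p_x$ and $d_p(x,P^+)=\tau(P^+)+O(1)$. Using (\ref{eq:after}) in the last step, we get
$$(y|z)^p_{P^+}\ge(y|z)^p_x-d_p(x,P^+)\ge|\tau(z)-\tau(P^+)|-O(1).$$
The numbers $\tau(P^+)$ are at least $1$ apart, by Lemma \ref{lem:classes}(1). By Lemma \ref{lem:rho}(1), the sum in (\ref{eq:sum}) is bounded by a geometric series with sum $O(1)$. This proves (\ref{eq:B}). The proof of (\ref{eq:B'}) is the same, with $P^-$ in place of $P^+$.

\subsubsection{$C^0$-small diffeomorphisms}

Let $p$ be regular. Among the three ways of splitting the marked points into two pairs, take one for which the total length of the two geodesics is least. These two geodesics are disjoint. Indeed, otherwise we could exchange their ends at a common point. The resulting paths have corners, because $p$ is regular, so another splitting would be strictly shorter.

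Choose a compact set $Z$ of regular quadruples with $\nu(Z)>1-a$. By continuity and compactness there is $\delta>0$ with the following property. If $p\in Z$ and $d_{C^0}(h,1)<\delta$, then $h^{-1}p$ is regular, and for some splitting $\{i,j\},\{i',j'\}$ the arcs
$$\gamma(p_i,p_j)\quad\text{and}\quad h\bigl(\gamma(h^{-1}p_{i'},h^{-1}p_{j'})\bigr)$$
are disjoint. Hence $d_p(1,h)\le5<L$. Every box meets $Z$ in a set of positive measure. So no pattern is between $1$ and $h$, or between $h$ and $1$. This proves property (2).

\subsubsection{The value of $Q$ on $\varphi$}

Let $P=(k,g)$ be between $1$ and $\varphi$, or between $\varphi$ and $1$. We first show that $\Omega(P)$ meets $\Omega$.

The quadruples in $\Omega(P)$ all of whose points lie in the interiors of holes of $E$ form a set of measure at least $\prod_i(\omega(E_i)-\eta)>a/4$. So this set contains a generic $p\notin Y\setminus Y_0$. Suppose that $p\in Y_0$. Then $\varphi$ fixes $p$, and it fixes a $p$-arc within distance $b$ of $1_p$. So $d_p(1,\varphi)\le2b<L$, which is impossible. Thus $p\notin Y$, that is, $p_i\in\Int E_{\pi(i)}$ for a permutation $\pi$.

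The vertex $1_p$ is within distance $2$ of the geodesic arc joining the marked points in $E_1$ and $E_2$. So it is adapted to $E$, and the same is true of $\varphi_p=\varphi(1_p)$. A link of $P$ stays $O(1)$-close to $[1_p,\varphi_p]$ along a length at least $L/2$. By Lemma \ref{lem:sep}, $gE_i$ meets no hole of $E$ other than $E_{\pi(i)}$. Hence $\omega(E_i)\le\omega(E_{\pi(i)})+\eta$ for all $i$. By (\ref{eq:eta}), $\pi$ is the identity. So $p\in\Omega(P)\cap\Omega$.

Use the coordinate $\tau$ on $[1_p,\varphi_p]$. The intervals $I_p(P_1),\ldots,I_p(P_N)$ tile its whole range, and their halves carry the labels $1,2,\ldots,2N$ in increasing order.

If $P$ is between $1$ and $\varphi$, then $I_p(P)$ overlaps some $I_p(P_{k'})$ by at least $L/2$. By Lemma \ref{lem:classes}, $P\sim P_{k'}$ and $k'=k$. Since $t_{P_k}(1,\varphi)>2\theta$, we conclude that $n^s_k(1,\varphi)=1$ for all $k$ and $s$.

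If $P$ is between $\varphi$ and $1$, then in the coordinate $\tau$ its half with label $2k$ precedes its half with label $2k-1$. Each of them overlaps some half of the tiling by at least $L/4$, and this must be the half with the same label. In the tiling these two labels occur in the opposite order, which is a contradiction. So $n^s_k(\varphi,1)=0$.

Therefore $Q(\varphi)={\bf 1}$, and Proposition \ref{prop:qm} is proved.

\subsection{Proofs of Lemmas \ref{lem:hyp}--\ref{lem:rho}}\label{sec:lemmas}

We begin with an observation.

\begin{itemize}
\item[($*$)] Two $p$-arcs contained in a finite piecewise smooth graph $\Theta\subset M$ with first Betti number at most $1$ are at distance at most $2$.
\end{itemize}
Indeed, $M\setminus\Theta$ has at most two components, and each marked point is the vertex of a small open sector missing $\Theta$. Two of these four sectors lie in the same component. This gives a $p$-arc adjacent to both of the given arcs.

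Call $(\alpha,\beta)$ an {\em admissible pair} if $\alpha,\beta$ are oriented $p$-arcs with different initial points and $\alpha\cap\beta$ is finite. Following \cite{HPW}, a {\em unicorn} of this pair is $\alpha$, or $\beta$, or a $p$-arc which is the union of an initial segment of $\alpha$ and an initial segment of $\beta$ having only their terminal point in common.

\subsubsection{Proof of Lemma \ref{lem:hyp}}

Parametrize $\alpha$ by $[0,1]$. For $s<1$ let $w_s$ be obtained by following $\beta$ until it first meets $\alpha[0,s]$, and then returning along $\alpha$. If there is no such meeting, put $w_s=\beta$. The arcs $w_s$, followed by $\alpha$, form a finite sequence from $\beta$ to $\alpha$ which consists of all the unicorns. Two consecutive terms lie in the union of an initial segment of $\alpha$ and an initial segment of $\beta$ with at most two common points. By ($*$) they are at distance at most $2$.

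Next let $\gamma$ be a third oriented arc, such that $(\alpha,\gamma)$ and $(\gamma,\beta)$ are admissible. We claim:

\begin{itemize}
\item[($**$)] Every unicorn $u$ of $(\alpha,\beta)$ is within distance $2$ of a unicorn of $(\alpha,\gamma)$ or of $(\gamma,\beta)$.
\end{itemize}
We may assume that $u\ne\alpha,\beta$. Follow $\gamma$ until it first meets $u$. If this does not happen before the end of $\gamma$, then $d(u,\gamma)\le2$ by ($*$). Otherwise, the union of $u$ with this segment of $\gamma$ is a tree which contains a unicorn of $(\alpha,\gamma)$ or of $(\gamma,\beta)$. Again ($*$) applies.

We use the criterion of Masur and Schleimer \cite{MS}, in the form of \cite[Proposition 3.1]{Bo}. Suppose that for all vertices $x,y$ of a graph we are given a connected subgraph $\cL(x,y)$ containing them. Suppose that $\cL(x,y)$ lies in the $h$-neighbourhood of $\cL(x,z)\cup\cL(z,y)$ for all $z$, and has diameter at most $h$ when $d(x,y)\le1$. Then the graph is hyperbolic, and $\cL(x,y)$ is at bounded Hausdorff distance from $[x,y]$, with constants depending only on $h$.

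Consider all admissible pairs $(\alpha,\beta)$ with $\alpha$ adjacent to $x$ and $\beta$ adjacent to $y$. Let $\cL(x,y)$ be the full subgraph on the vertices within distance $1$ of a unicorn of such a pair. It is connected and contains $x$ and $y$, by the first paragraph.

Given such a pair and a vertex $z$, choose $\gamma$ adjacent to $z$ and starting at a marked point other than the initial points of $\alpha$ and $\beta$. By a small perturbation we make $\gamma\cap(\alpha\cup\beta)$ finite. Then ($**$) gives the first hypothesis of the criterion.

If $d(x,y)\le1$, we can choose such a $\gamma$ adjacent to both $x$ and $y$. Indeed, either $x\cup y$ has connected complement, or it is a closed curve and each complementary component contains sectors at both of its marked points. The unicorns of $(\alpha,\gamma)$ lie in $\alpha\cup\gamma$, so they are adjacent to $x$. Likewise those of $(\gamma,\beta)$ are adjacent to $y$. By ($**$), $\cL(x,y)$ has diameter $O(1)$. This proves the lemma.

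The proof also gives the following. The unicorns of an admissible pair $(\alpha,\beta)$ form a chain from $\beta$ to $\alpha$ with steps at most $2$, lying within $O(1)$ of $[\alpha,\beta]$. Consequently:

\begin{itemize}
\item[(U)] The set of unicorns of $(\alpha,\beta)$ is at Hausdorff distance $O(1)$ from $[\alpha,\beta]$.
\end{itemize}

\subsubsection{Truncation of arcs}

Let $X$ be a compact connected subsurface which contains one marked point, in its interior. A {\em stem} is an embedded piecewise smooth arc from another marked point to $\partial X$, which contains no further marked point and no further point of $X$. Let $\xi$ be a stem. Let $\hat\xi$ be a $p$-arc obtained by prolonging $\xi$ through $\Int X$ to the marked point of $X$. We claim:

\begin{itemize}
\item[(T)] If the $p$-arc $v$ misses $X$, and the $p$-arc $w$ either contains $\xi$ or misses $\xi$, then $d(\hat\xi,v)\le d(w,v)+1$.
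\end{itemize}

Take a geodesic $w=w_0,w_1,\ldots,w_n=v$. If $w_i$ misses $X$, put $w_i'=w_i$. Otherwise $w_i$ contains a stem, and we let $w_i'$ be a prolongation of that stem. If $w\supset\xi$ we take $w_0'=\hat\xi$. Stems of adjacent arcs end at different points of $\partial X$, and $X$ remains connected when it is slit along one prolongation. So the prolongations can be chosen one after another in such a way that $w_0'$ is equal or adjacent to $\hat\xi$, and each $w_i'$ is adjacent to $w_{i-1}'$. Since $w_n'=v$, this proves (T).

\subsubsection{Proof of Lemma \ref{lem:sep}}

Let $X'$ be a hole of $D'$ which meets a hole $X$ of $D$ containing a different marked point. The vertices $u,v$ are within distance $3$ of arcs missing $X$. After replacing one of these by a nearby adjacent arc, they form an admissible pair, and all its unicorns miss $X$. By (U), every point of $[u,v]$ is within $O(1)$ of an arc missing $X$. Likewise, every point of $[u',v']$ is within $O(1)$ of an arc missing $X'$.

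Since $X'$ is connected, it contains a stem $\xi$ for $X$, starting at the marked point of $X'$. A point within distance $K$ of both geodesics is within $K+O(1)$ of an arc $\alpha$ missing $X$, and of an arc $\alpha'$ missing $X'$. The arc $\alpha'$ misses $\xi$. By (T),
$$d(\hat\xi,\alpha)\le d(\alpha',\alpha)+1\le2K+O(1).$$
So all such points lie within $3K+O(1)$ of the single vertex $\hat\xi$.

\subsubsection{Proof of Lemma \ref{lem:move}}

Replacing $u$ by a nearby adjacent arc with the same endpoints, we may assume that $u\cap\zeta$ is finite. Orient $\zeta$ and $u$ from different endpoints. The set $\cU$ of unicorns of $(\zeta,u)$ is the same for $p$ and for $p'$. Let $\cU_0\subset\cU$ consist of those which miss $X$. There is a diffeomorphism supported in $\Int X$ taking $p_i$ to $p_i'$. So $d(v,\cU_0)$ is the same in $\cG_p$ and in $\cG_{p'}$. By (U), $(u|\zeta)_v=d(v,\cU)+O(1)$ in each graph. It therefore suffices to show that $d(v,\cU_0)\le d(v,\cU)+3$ in each of them.

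This is clear if $\zeta$ misses $X$. Otherwise let $\xi$ be the initial segment of $\zeta$ up to its first point in $X$. It is a stem, and every $w\in\cU\setminus\cU_0$ contains it. By (T), $d(\hat\xi,v)\le d(w,v)+1$.

Follow $u$ until it first meets $\xi$, and then return along $\xi$. This gives a unicorn $w_*\in\cU_0$, and $w_*\cup\hat\xi$ is a tree. By ($*$), $d(w_*,\hat\xi)\le2$. Hence $d(w_*,v)\le d(w,v)+3$, as required.

\subsubsection{Proof of Lemma \ref{lem:rho}}

We use the standard construction of visual metrics \cite[Chapter 7]{GH}. Fix a vertex $v$ of $\cG_p$ and put $\varrho(\alpha,\beta)=\exp(-\eps(\alpha|\beta)_v)$. For a small absolute $\eps$, hyperbolicity gives
$$\varrho(\alpha,\gamma)\le\sqrt2\max\bigl(\varrho(\alpha,\beta),\varrho(\beta,\gamma)\bigr).$$
Let $\bar\rho_v(\alpha,\beta)$ be the infimum of the sums $S=\sum_{i=1}^n\varrho(\alpha_{i-1},\alpha_i)$ over chains $\alpha=\alpha_0,\ldots,\alpha_n=\beta$ with $n\ge1$. It satisfies the triangle inequality, and $\varrho/2\le\bar\rho_v\le\varrho$. For the lower bound, choose a step such that the sums before it and after it are each at most $S/2$. Induction on $n$ and two applications of the displayed inequality give $\varrho(\alpha,\beta)\le2S$.

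For $x\in\Ham(M)$ and generic $p$, let $V_x(p)$ be the set of $p$-arcs from $p_3$ to $p_4$ which are disjoint from $x_p$. It is non-empty, and its elements are adjacent to $x_p$. Define
$$\rho^p_w(x,y)=\sup\{\bar\rho_v(\alpha,\beta):\ v\in V_w(p),\ \alpha\in V_x(p),\ \beta\in V_y(p)\}.$$
Items (1) and (2), the symmetry and the equivariance follow at once.

For $p'$ close to $p$, choose a diffeomorphism $\psi_{p'}$ taking $p$ to $p'$, which tends to the identity as $p'\to p$. It induces an isomorphism $\cG_p\to\cG_{p'}$. If $\alpha\in V_x(p)$, then $\psi_{p'}(\alpha)\in V_x(p')$ for $p'$ sufficiently close to $p$, because $x_{p'}$ depends continuously on $p'$. This proves lower semicontinuity. It also proves that $d_p(x,y)$ is locally bounded. The last assertion follows in the same way, since an arc contained in $O$ remains in $O$ after applying $\psi_{p'}$.

\subsection{Additional remarks}\label{sec:remarks}

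\subsubsection{An explicit element}

The epimorphisms in Theorem \ref{thm:main} are obtained with the axiom of choice, but the elements that they detect are concrete. The homeomorphism $\Phi(1,1,1,\ldots)=\prod_j\varphi_j$ is smooth away from one point and is generated by a continuous Hamiltonian. By (\ref{eq:key}), for no $m\ge2$ is it a product of $m$-th powers and commutators in $G$.

\subsubsection{What remains open}

Every cotorsion group is the direct sum of a divisible torsion group, a torsion-free cotorsion group, and a group of the form $\Ext(\Q/\Z,T')$ with $T'$ a reduced torsion group \cite[Section 55]{Fu}. Apply this to a complement of $\cZ$ in $A$. By (F3), $\cZ$ absorbs the torsion-free summand. Writing $T_d$ for the maximal divisible subgroup of $T$, we get
$$A\;\cong\;\bigl(\R\times\widehat\Z^\N\bigr)\oplus T_d\oplus\Ext(\Q/\Z,\,T/T_d).$$
So the isomorphism type of $A$ is now determined by its torsion subgroup, which we do not compute.

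The elements $\Phi(\chi_t)$ lie in $\Hameo$, and so they are invisible in the quotient $\FHomeo/\Hameo$ studied in \cite{Bu}. Our argument does not decide whether that quotient, or $G/\FHomeo$, has a proper subgroup of finite index. To decide this by the same method, one would need a version of Proposition \ref{prop:qm} in which $Q$ is controlled by Hofer's norm.

\end{document}
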